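\documentclass[a4paper,11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide,hyperref}

\newtheorem{theo}{Theorem}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\numberwithin{equation}{section}

\def\be{\begin{equation}}
\def\ee{\end{equation}}
\def\CC{\mathbb{C}}
\def\T{\mathbb{T}}
\def\E{\mathbb{E}}
\def\En{\mathcal{E}}
\def\LL{\mathcal{L}}
\def\M{\mathcal{M}}
\def\HH{\mathcal{H}}
\def\nab{\nabla}
\def\ep{\varepsilon}
\def\dist{\operatorname{dist}}
\def\Ent{\operatorname{Ent}}
\def\osc{\operatorname{osc}}
\def\Re{\operatorname{Re}}
\def\SO{\mathrm{SO}(2)}
\def\ls{\lesssim}

\title[Orientational order for Riesz and Lennard-Jones gases]{Orientational order at positive temperature for Riesz and Lennard-Jones gases as a consequence of universal optimality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
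The triangular lattice is now known to be universally optimal, and hence to be a ground state for a large class of pair potentials in the plane. We prove that its orientational order survives at positive temperature. For the Riesz potentials $r^{-s}$ with $s>4$ and for the Lennard-Jones potential, at every temperature and every large enough activity, there is a Gibbs state in which nearly all bonds between neighbors are nearly parallel to the axes of one triangular lattice. Rotation symmetry is thus spontaneously broken. The potentials are not truncated and no kind of defect is excluded. The proof absorbs the defects and the tail of the potential, one scale at a time, into a uniformly convex Hamiltonian.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Universal optimality and the main question}
We identify $\mathbb R^2$ with $\CC$. The triangular lattice $\Lambda=\mathbb Z+e^{i\pi/3}\mathbb Z$ has density $\varrho=2/\sqrt3$. Cohn and Kumar \cite{ck} conjectured that $\Lambda$, like the $E_8$ and Leech lattices, has the least energy among configurations of its density for every potential
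\be\label{cm}
v(r)=\int_0^\infty e^{-tr^2}\,d\nu(t),\qquad \nu\ge0 .
\ee
Dimensions 8 and 24 were settled in \cite{five}. By superposing heat kernels, Petrache and Serfaty \cite{ps} showed that the conjecture also determines the ground state energy of Coulomb and Riesz gases. The planar case was settled in two recent preprints, which construct the sharp linear programming bounds predicted in \cite{ck}. We use the result in this form, and only in the proof of Lemma~\ref{stab}.

\begin{theo}[OpenAI \cite{o1,o2}]\label{lp}
For every $t>0$ there is a radial Schwartz function $f$ on $\mathbb R^2$ with $f(z)\le e^{-t|z|^2}$, $\hat f\ge0$ and $\varrho\hat f(0)-f(0)=\sum_{b\in\Lambda\setminus0}e^{-t|b|^2}$.
\end{theo}

These results, like the crystallization theorem of Theil \cite{theil}, concern zero temperature. The physical question behind them is whether the gas has a solid phase \cite{blanclewin}. At positive temperature, vacancies, pairs of dislocations and misoriented grains of every size occur with positive density, and one has to show that they do not destroy the order.

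\subsection{Gibbs states and orientational order: definitions and earlier work}
By a \emph{Gibbs state} for a potential $V$, inverse temperature $\beta$ and activity $\mathsf z$ we mean a tempered solution of the equilibrium equations, as in \cite{ruelle}. In the plane, translation symmetry is not broken by short-range forces \cite{mermin,fp,richt}. As Mermin observed, the directions of the bonds may nevertheless be ordered, and this is a basic premise of the theory of two-dimensional melting \cite{nh}.

Given a length $a$, call a pair of particles a \emph{bond} if their distance is at most $1.1a$ and neither has another particle within distance $a/2$. For a stationary point process, let $\mathsf n_a$ be the mean number of bonds per unit area. Let $\psi_a$ be the mean per unit area of the sum of $e^{6i\theta}$ over the bonds, where $\theta$ is the direction of the bond. We call the process \emph{$\iota$-ordered} if
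\[
|\psi_a|>(1-\iota)\,\mathsf n_a\quad\text{for some }a .
\]
A rotation by $\theta$ multiplies $\psi_a$ by $e^{6i\theta}$. One $\iota$-ordered Gibbs state with $\iota<1$ therefore gives a whole circle of distinct Gibbs states.

Order of this kind has been proved in models that build in a reference lattice or restrict the defects \cite{mr,hmr,gaal,aumann}. In three dimensions, long-range order is known for linearly elastic models with dislocations \cite{bchmr,gt}. Phase transitions of any kind for identical particles in the continuum have been obtained for specially designed interactions, such as Kac potentials with a four-body term \cite{lmp}, saturated interactions \cite{dr}, and a radial pair potential with a slowly decaying tail \cite{o3}. We know of no published proof that a Riesz or Lennard-Jones gas in the plane has more than one Gibbs state.

\subsection{Result}
Fix $s\in(4,5)$ and set
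\[
\|w\|=\sup_{r>1/2}\sum_{n=0}^3r^{s+n}|w^{(n)}(r)|,
\]
\[
\mu(w)=\frac12\sum_{b\in\Lambda\setminus0}\Big(w(|b|)-\frac{|b|}2w'(|b|)\Big),\qquad
p(w)=-\frac1{2\sqrt3}\sum_{b\in\Lambda\setminus 0}|b|w'(|b|).
\]
The last two quantities are the chemical potential and the pressure of $\Lambda$ at zero temperature.

\begin{theo}\label{main}
Let $v$ be given by \eqref{cm}. Assume that the support of $\nu$ has an accumulation point in $(0,\infty)$ and that $v(r)=O(r^{-s'})$ at infinity for some $s'>s$. There is $\epsilon>0$, and for every $\iota>0$ there is $\beta_0$, such that the following holds. If
\[
\|V-v\|\le\epsilon,\qquad V\ge(1-\epsilon)v-\epsilon\ \text{ on }(0,\tfrac12],\qquad\beta\ge\beta_0,
\]
then there is a translation-invariant, ergodic, $\iota$-ordered Gibbs state for $V$ at inverse temperature $\beta$ and activity $e^{\beta\mu(V)}$.
\end{theo}

\begin{coro}\label{lj}
Let $V$ be a Riesz potential $r^{-s}$ with any exponent $s>4$, or the Lennard-Jones potential $4(r^{-12}-r^{-6})$. For every $\beta>0$, every $\iota>0$ and every large enough activity, the planar gas has a translation-invariant, ergodic, $\iota$-ordered Gibbs state.
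\end{coro}

The Gibbs state is unique at small activity, so these gases have a phase transition. The theorem also applies to $e^{-mr}/r$ and to the interaction $K_0(mr)$ of Abrikosov vortices in the London model, for every $m>0$.

Our method does not reach the exponents $s\le4$. In particular the existence of a solid phase remains open for the Coulomb gas, whose fluid phase is constructed in \cite{bl}. A single Gaussian is not covered either.

The proof has three parts.
\begin{enumerate}
\item Optimality for \emph{all} Gaussians implies, by analyticity in $t$, that defects and strain have a definite local cost. Stability estimates for the Coulomb energy have been announced in \cite{rig}.
\item Adding a multiple of the total area turns the elastic energy into a convex function that is still invariant under rotations. We compute the free energy of such a Hamiltonian on an arbitrary triangulation, with an error far smaller than the cost of its dislocations.
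\item An isolated neutral cluster of defects is replaced by perfect lattice. Its weight becomes a very small smooth function of the surrounding positions, which can be added to the Hamiltonian without losing convexity. The tail of the potential is absorbed in the same way, and the procedure is repeated at growing scales.
\end{enumerate}

Several ideas are borrowed. Convexification by a null Lagrangian comes from \cite{ft,cdkm}, and was used at positive temperature in \cite{abkm}. Geometric rigidity was brought to this problem in \cite{hmr}. Grouping defects by scale goes back to \cite{fs}, extracting small activities to \cite{by}, and recovering convexity by a partial integration to \cite{cdm}. We also use the coupling of \cite{fus} and an infrared regulator in the style of \cite{wett}.

\section{Proofs}
Constants $c,C$, and those implicit in $\ls$, depend only on $v$ and $s$. We take $\beta$ large. Put $\sigma=(s-4)/10$, $\ep=\sigma/100$ and
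\[
L_k=(1+\ep)^k\beta^{1/3},\qquad\rho_k=e^{L_k},\qquad\rho_k^{(t)}=\rho_k^{1+t\ep/10},\qquad\tau_k=\rho_k^{-2-3\sigma}.
\]
Thus $\rho_k^{(10)}=\rho_{k+1}$. Radii are tacitly rounded to integers. With smooth cutoffs we write $V=V_0+\sum_{k\ge0}W_k$, where $V_0$ has range $2\rho_{-1}$ and $W_k$ is supported in $[\rho_{k-1},2\rho_k]$. Then $|W_k|\le\rho_k^{-4-9\sigma}$.

We write $\|u\|$ for the graph norm on $\Lambda$ and $B_n$ for the triangulated hexagon $\{\|u\|\le n\}$. In a triangulated surface, $d$ is the graph distance and $B(i,n)$ is a ball. A \emph{chart} of radius $n$ at $i$ is an orientation-preserving simplicial embedding of $B_n$ that sends $0$ to $i$. Fields on vertices are extended affinely to triangles. Gradients refer to the unit equilateral triangle, and $\|\nab w\|$ is the $\ell^2$ norm over triangles.

We use two standard tools.
\begin{itemize}
\item \emph{Rigidity} \cite{fjm}. On a hexagon, or a hexagonal annulus of fixed shape, every field $y$ satisfies $\|\nab y-R\|\ls\|\dist(\nab y,\SO)\|$ for some rotation $R$.
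\item \emph{Log-concavity} \cite{brl,bgl}. Let a probability measure be proportional to $e^{-\HH}$ with $D^2\HH[w,w]\ge|w|_q^2$ for a Euclidean norm $|\cdot|_q$. Then $\operatorname{Var}F\le\E|DF|_{q*}^2$. A $1$-Lipschitz function exceeds its mean by $t$ with probability at most $e^{-t^2/2}$. Relative entropy is at least half the squared Wasserstein distance (Talagrand's inequality).
\end{itemize}

\subsection{Stability of the lattice}\label{s.stab}
We first triangulate an arbitrary configuration on a large flat torus. Choose uniformly a maximal set of particles at mutual distances at least $0.9$, and attach every other particle to the nearest chosen one. Insert auxiliary points one at a time, uniformly among the points farther than $0.9$ from all chosen and auxiliary points, for as long as this is possible. Move each auxiliary point by an independent uniform vector of length at most $0.01$. The Delaunay triangulation of the chosen and auxiliary points has edge lengths in $[0.88,1.82]$, areas bounded below, and degrees at most $12$.

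Let $x_i$ be the position of the vertex $i$, let $N_i\ge0$ be its number of particles, and let $A_i$ be a third of the area of its star. For an edge $e$ with vector $dx(e)$, put $\ep_e=|dx(e)|-1$. Fix a small absolute constant $\delta_0$. A vertex is \emph{rough} if it lies on a triangle that has a vertex with $N\ne1$ or an edge with $|\ep_e|>\delta_0$. Put
\[
q_i=\sum_{e\ni i}\ep_e^2+(1+N_i^2)\mathbf 1_{i\text{ rough}} .
\]
If $B(i,10n)$ contains no rough vertex, there is a chart of radius $n$ at $i$, on which $x$ changes distances by a factor $1+O(\delta_0)$ \cite{john}.

We now write the excess energy of a potential $w$ as a sum over vertices:
\be\label{excess}
\frac12\sum_{z\ne z'}w(|z-z'|)-\mu(w)\sum_iN_i+p(w)\sum_iA_i=\sum_ie_i(w).
\ee
Start by giving to $i$ the terms that involve $N_i$, $A_i$, or a particle $z$ of $i$. For $b\in\Lambda\setminus0$, linearize $|x_{i+b}-x_i|-|b|$ by integrating the strain along the segment. This gives a combination $l_{i,b}$ of the $\ep_e$ along the segment, with bounded coefficients that sum to $|b|$. If $B(i,10\|b\|)$ has no rough vertex, we remove $\frac12w'(|b|)l_{i,b}$ from $i$ and share each of its terms between the two ends of the corresponding edge. This defines $e_i(w)$. Far from rough vertices,
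\be\label{flat}
\begin{split}
e_i(w)={}&\frac12\sum_{b\neq0}\big[w(|x_{i+b}-x_i|)-w(|b|)-w'(|b|)l_{i,b}\big]\\
&+\frac12\sum_{b\neq0}|b|w'(|b|)\Big[\frac16\sum_{e\ni i}\ep_e-\frac{A_i-\varrho^{-1}}{\sqrt3}\Big],
\end{split}
\ee
and each bracket vanishes to second order at rigid motions.

Let $\|w\|_*=\|w\|+\sup_{r\le1/2}|w|$, and let $w=\sum_nw^{[n]}$ be a smooth dyadic decomposition. Counting pairs when a rough vertex is near, and using \eqref{flat} with rigidity otherwise, we get
\be\label{dyadic}
\sum_{i\in B(j,n)}|e_i(w^{[n]})|\ls\|w\|_*\,n^{4-s}\sum_{i\in B(j,Cn)}q_i .
\ee
The factor $n^{4-s}$ improves to $n^{2-s}$ if $B(j,Cn)$ has no rough vertex.

\begin{lem}\label{stab}
There is $c_0>0$ such that the following hold if $\epsilon$ is small.
\begin{enumerate}
\item For large $\beta$, every periodic configuration satisfies $\sum_ie_i(V_0)\ge c_0\sum_iq_i$.
\item Let $\iota'>0$, let $n$ be large, and then let $\beta$ be large. Let $Z$ be a set of vertices that contains all rough vertices within distance $\rho_0$ of it. There is a function $0\le\eta\le1$, equal to $1$ within distance $n$ of $Z$ and to $0$ beyond $Cn^2$, with $|\nab\eta|\ls1/n$, such that
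\[
\sum_i\eta(x_i)^2e_i(V_0)\ge c_0\sum_i\eta(x_i)^2q_i-\iota'\mathcal N,\qquad\mathcal N=|Z|+\sum_{d(i,Z)\le n^4}q_i .
\]
\end{enumerate}
\end{lem}

\begin{proof}
We prove (2). The proof of (1) is the same, with $\eta=1$ and $\mathcal N=\sum q_i$.

Let $d_Z$ be a smooth regularized distance to $Z$, and take for $\eta$ a smooth function of $\log d_Z/\log n$. Then $|\nab^j\eta|\ls d_Z^{-j}/\log n$ for $1\le j\le 4$, so $\int|\nab\eta|^2\ls|Z|/\log n$. Consider any sequence of such data with $n\to\infty$ and $\rho_{-1}\ge n^{10}$. Along an ultrafilter, define
\[
\Theta=\lim\mathcal N^{-1}\sum\eta(x_i)^2q_i,\qquad\mathfrak l(w)=\lim\mathcal N^{-1}\sum\eta(x_i)^2e_i(w),
\]
where $w$ is cut off at range $2\rho_{-1}$. This pair has three properties.

(a) $|\mathfrak l(w)|\le C\Theta\|w\|_*$. This follows from \eqref{dyadic}, because $\eta$ varies by $o(1)$ over bounded distances. Ranges above $n^4/C$ contribute $o(\mathcal N)$, since the support of $\eta$ has $O(n^4|Z|)$ vertices.

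(b) $\mathfrak l(g_t)\ge0$ for $g_t(r)=e^{-tr^2}$. Indeed,
\[
\sum\eta(x_i)^2e_i(g_t)=\frac12\sum_{z\ne z'}\eta(z)\eta(z')g_t(|z-z'|)-\mu(g_t)\sum_z\eta(z)^2+p(g_t)\int\eta^2+o(\mathcal N),
\]
since each error term is either quadratic in the oscillation of $\eta$, or the product of this oscillation and some $\ep_e$. Let $f$ be as in Theorem~\ref{lp}. Its bound holds for all dilates of $\Lambda$, with equality at $\Lambda$. Hence $\mu(g_t)=\varrho\hat f(0)-f(0)/2$ and $p(g_t)=\varrho^2\hat f(0)/2$. Replace $g_t$ by $f$ in the double sum, and apply $\hat f\ge0$ to the measure $\eta\,(\sum_z\delta_z-\varrho)$. With $\xi=f*\eta-\hat f(0)\eta$, the right side is then at least
\[
\varrho\Big(\sum_z\eta\xi(z)-\varrho\int\eta\xi\Big)+\frac{\varrho^2}2\int\eta\xi+o(\mathcal N).
\]
The last integral is $O(\int|\nab\eta|^2)$. The bracket is a quadrature error, bounded by $\int|\nab(\eta\xi)|$ and by $\xi$ times the strain. It is $o(\mathcal N)$, because $|\xi|+d_Z|\nab\xi|\ls d_Z^{-2}$, and $\xi,\nab\xi=O(n^{-10})$ within distance $n/2$ of $Z$.

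(c) $\Theta\le C\sum_{j=1}^3|\mathfrak l(w_j)|$ for three fixed smooth functions of $r^2$. Call a pair of particles wrong if its length is at most $1.2$ and is not within $\delta_0$ of $1$.
\begin{itemize}
\item Take $w_1\ge0$, supported in $[0,1.5]$ and positive on $[0,1.2]$ except for a double zero at $1$. It controls the wrong pairs, hence the $N_i^2$ with $N_i\ge2$, and the strains at vertices that are not rough.
\item Take $w_2=-1$ on $[1-\delta_0,1+\delta_0]$, supported in $[0.9,1.1]$. Away from wrong pairs, $2e_i(w_2)$ is six minus the number of neighbors of the particle $i$. This number of neighbors is at most six, and $i$ is not rough if it equals six. So $w_1$ and $w_2$ control all rough vertices with $N_i\ge1$.
\item Take $w_3=1-r$ near $1$, supported in $[0.9,1.1]$. Then $e_i(w_3)=\sqrt3A_i\ge c$ at auxiliary vertices, and the other $e_i(w_3)$ are already controlled.
\end{itemize}

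Let $v^T$ be the part $t\le T$ of \eqref{cm}, and let $T_0$ exceed an accumulation point of the support of $\nu$. The functionals that satisfy (a)--(c) with $\Theta=1$ form a weak-$*$ compact set. If one of them had $\mathfrak l(v^{T_0})=0$, the nonnegative analytic function $t\mapsto\mathfrak l(g_t)$ would vanish identically. Gaussians span a dense subspace of the radial Schwartz functions, so this contradicts (c). By compactness, homogeneity and (b), there is $c_0>0$ with $\mathfrak l(v^T)\ge2c_0\Theta$ for all $T\ge T_0$.

Finally, lowering $V$ on $(0,\frac12]$ lowers each $e_i$. After doing so we may assume that $\|V-v^T\|_*$ is as small as we wish, by taking $T$ large and then $\epsilon$ small. The estimate behind (a) now shows that no sequence can violate the lemma.
\end{proof}

\subsection{A convex Hamiltonian}\label{s.convex}
We choose, in this order, a small $\lambda$, large integers $n_*$ and $n_0$, a small $\delta$, and a large $n_1$. None of them depends on $\beta$. In this subsection the constants $c$ do not depend on these choices.

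\emph{The weak term.} Write a matrix as $Fu=\alpha u+\gamma\bar u$, so that $\det F=|\alpha|^2-|\gamma|^2$. Put
\[
U^\flat(F)=\lambda\big(|\alpha|^2+|\gamma|^2+g(|\alpha|)\big).
\]
Here $g$ is smooth, constant near $0$, quadratic at infinity and comparable to $(t-1)^2$, with $g''\ge-1$ and $g'(t)\ge-t$. Then $D^2U^\flat\ge c\lambda$, and $U^\flat-\lambda\det$ is comparable to $\lambda\dist^2(\cdot,\SO)$.

\emph{The main term.} Let $e_i^*$ be \eqref{flat} for the potential $\sum_{n\le n_*}V_0^{[n]}$. Apply Lemma~\ref{stab}(1) and \eqref{dyadic} to periodic perturbations of affine images of $\Lambda$. This shows that the Hessian of $\sum e_i^*$ at the identity, viewed as a form in the linearized strains, is at least $c\sum\ep_e^2$.

The strains that come from displacements are those whose linearized curvature vanishes at every vertex. Adding a large multiple of the squared curvature does not change the form on these, and makes its $3\times3$ Fourier symbol at least $c/2$ at all frequencies. A finite-range form that is positive on all edge fields can be localized with a slowly varying weight $\chi$. Take $\chi$ radial and supported in $B_{n_0/2}$, with $\sum\chi_i^2=1$. Let $\langle\cdot\rangle$ be the sum over the triangles $T$ of $B_{n_0}$, divided by $3n_0^2$. For a small $c_1>0$ and large $n_0$, the function
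\[
W=\sum_i\chi_i^2(e_i^*-c_1q_i)+c_1\Big\langle\sum_{e\subset T}\ep_e^2\Big\rangle
\]
satisfies $W\ge c\langle\dist^2(\nab x,\SO)\rangle$ near rigid motions. Its translates add up to $\sum e_i^*$.

The Hessian of $\det$ is positive on antisymmetric matrices. So $U_1=W+\lambda\langle\det\nab x\rangle$ has Hessian at least $c\lambda\langle|\nab w|^2\rangle$ in a thin tube around the rigid motions. Let $U_0$ be obtained from $\langle U^\flat(\nab x)\rangle$ by three changes: increase the coefficient of $|\gamma|^2$, increase $g''$ near $1$ while keeping the lower bounds on $g,g',g''$, and subtract a tiny constant. We can arrange that $U_0<U_1$ at rigid motions and $U_0>U_1$ near the boundary of the tube. Let $U$ be a regularized maximum of $U_0$ and $U_1$ in the tube, and $U_0$ outside. Then $U$ has bounded second and third derivatives, and
\be\label{U}
D^2U[w,w]\ge c\lambda\langle|\nab w|^2\rangle,\qquad U-\lambda\langle\det\nab x\rangle\ge c\lambda\langle\dist^2(\nab x,\SO)\rangle .
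\ee
Call a triangle \emph{strained} if $\dist(\nab x,\SO)>\delta$. We choose $\delta$ so that $U=U_1$ when no triangle is strained.

\emph{The tail terms.} For dyadic $n>n_*$, average \eqref{flat} for $V_0^{[n]}$ over $i\in B_n$. This is a function of the edge lengths and of the ratios $|x_{i+b}-x_i|/|b|$. We truncate these variables smoothly outside a neighborhood of $1$. The result lives on a hexagon of radius $Cn$ and has Hessian $O(n^{-s}\|\nab w\|^2)$ everywhere. We take $n_*$ so large that the Hessians of all translates of all tail terms add up to much less than $c\lambda\|\nab w\|^2$.

\emph{Complexes.} A \emph{complex} $G$ is an oriented simplicial triangulation of the torus with degrees at most $12$, in which some triangles are declared to be \emph{cores}. Every vertex of degree other than six must lie on a core. We write $|G|$ for the number of vertices. A \emph{placement} is a map $x$ of degree one from $G$ to $\T=\CC/\LL\Lambda$ that is affine on triangles. It need not be injective, but it always satisfies
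\be\label{area}
\sum_T\det\nab x=2\LL^2 .
\ee
To integrate over $(G,x)$ means to sum over labeled complexes with weight $1/|G|!$, to sum over homotopy classes of placements, and to integrate over the positions of the vertices.

The Hamiltonian $H_0$ is $\beta$ times the sum of the following:
\begin{itemize}
\item $U$, at each vertex that has a core-free chart of radius $n_1$;
\item $U^\flat(\nab x)$ on each triangle, with the weight that brings the coefficient of $\lambda\det\nab x$ on that triangle up to $1$;
\item each tail term of radius $n$, at each vertex that has a core-free chart of radius $100n$;
\item the negligible constant $\mu(V_0)-\mu(V)$ at each vertex.
\end{itemize}
Its Hessian lies between two constant multiples of $\beta\|\nab w\|^2$.

In the triangulation of a particle configuration, the cores are the triangles that are strained or have a vertex with $N\ne1$. The difference $\sum e_i(V_0)+\lambda\sum\det\nab x-H_0/\beta$, without the constants per vertex, is a sum over the components of the $\rho_0$-neighborhood of the cores. We claim that a component whose set of core vertices is $Z$ contributes at least
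\be\label{peierls}
c\delta^2\sum_{i\in Z}(1+N_i^2).
\ee
To see this, apply Lemma~\ref{stab}(2) with $n_1=Cn^4$ and $\iota'\ll\delta^2$. Up to $o(\mathcal N)$, what remains of $\sum e_i^*$ is a sum of translates of $W$ with weights $1-\eta^2$. Together with the lemma, this gives $c\sum q_i$ wherever $U^\flat$ is used. That pays for $U^\flat-\lambda\det$, and by \eqref{dyadic} for the tail terms with $n\le n_1/C$. Each longer tail term leaves $O(n^{4-s})\sum_Z(1+N_i^2)$. Every core contributes at least $c\delta^2$ to $\sum q_i$, and \eqref{peierls} follows.

\subsection{The representation at level $k$}\label{s.rep}
Fix a large integer $K$. We shall construct Hamiltonians $H_k$ for $k\le K$. The Hamiltonian $H_{j+1}$ is obtained from $H_j$ by adding a \emph{soft term} $U^{(j)}$, of radius $n=\rho_j^{(4)}$, at each vertex that has a core-free chart of radius $100n$. Like the other terms, it is invariant under rigid motions of $x$ and under the rotations of $\Lambda$. It satisfies
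\be\label{soft}
|U^{(j)}|\ls\tau_j,\qquad|DU^{(j)}[w]|\ls\beta\tau_j\|\nab w\|,\qquad|D^2U^{(j)}[w,w]|\ls\beta\tau_j\|\nab w\|^2 .
\ee
So the Hessian of $H_k$ remains comparable to $\beta\|\nab w\|^2$, uniformly in $k$.

Each $H_k$ has its own lattice spacing. For a uniformly convex function $\HH$, let
\[
\Gamma(\HH)=\min\{\E\HH(\zeta)-\Ent\zeta:\ \E\zeta=0\},
\]
where $\Ent$ is differential entropy. The minimizer is the Gibbs measure of $\HH$ plus a suitable linear function. Let $\mathsf A_\ell\zeta(i)$ be the average of $\zeta$ over $B(i,\ell-1)$, and put $\M_\ell(\zeta)=\beta\ell^{-2}\sum_i|\mathsf A_\ell\zeta(i)|^2$. Let $\ell_*$ be a power of two close to $\rho_K^{10}$, and let $N=10^4\ell_*$. On $\Lambda/N\Lambda$ define
\[
f_k(\alpha)=N^{-2}\,\Gamma\big(H_k(\alpha u+\cdot)+\M_{\ell_*}\big),\qquad\alpha\in\CC .
\]
Let $a_k$ minimize $f_k(a)/a^2$ over $[0.9,1.1]$, and let $P_k$ be the minimum.

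A \emph{$k$-pattern} consists of a complex $G$ together with the following data:
\begin{itemize}
\item a set of \emph{marked} triangles, which are not cores;
\item sets $F_0,\dots,F_{k-1}$ of vertices, called \emph{flags};
\item a set $X$ of vertices, called \emph{spots};
\item a numbered list of \emph{legs}. A leg is a vertex $i$ with an offset $\xi\in\CC$, $|\xi|\le\rho_k$, and its position is $x_i+\xi$.
\end{itemize}
Marked triangles and flags record large deformations. Spots carry small bounded weights. Legs remember the particles that interact through some $W_j$ with $j\ge k$. Let $D_0$ be the set of vertices of cores and marked triangles, and let $D_{j+1}=D_j\cup F_j$.

A \emph{$j$-cluster} is a nonempty set $\gamma\subset D_j$ of diameter at most $2\rho_j$, at distance more than $\rho_j^{(3)}$ from $D_j\setminus\gamma$. Put $R=\rho_j^{(2)}$. A \emph{capsule} for $\gamma$ is an embedded copy of the annulus $\{\rho_j^{(1)}\le\|u\|\le R\}$ with the following three properties, where $C_1$ is a large constant.
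\begin{itemize}
\item Its inner boundary bounds a disc that contains $\gamma$ and lies within distance $10\rho_j^{(1)}$ of $\gamma$.
\item On the union of this disc and the annulus, $\sum_T(1+|\nab x|^2)\le C_1R^2$ and $\osc x\le C_1R$.
\item For some dyadic $r\in[4\rho_j^{(1)},R/10]$ and some rigid motion $\mathsf g$,
\be\label{shell}
\beta r^{-2}\sum_{r\le\|u\|<2r}|x_u-\mathsf g(a_ju)|^2\le C_1L_j .
\ee
\end{itemize}
A vertex is \emph{$j$-calm} if it has a chart of radius $\rho_j^{(8)}$ on which $x$ is uniformly within $\rho_j^{1/2}$ of a similarity with ratio in $[\frac12,2]$, and $\|\nab x\|^2\le100\rho_j^2$ on each hexagon of radius $\rho_j$ in this chart.

The majorant of our weights is $\bar K_k=(2-2^{-k})^{|D_k|}e^{-c\beta\#\mathrm{cores}}$, multiplied by the indicator of the following conditions.
\begin{itemize}
\item All marked triangles are strained.
\item For $j<k$, no $j$-cluster has a capsule.
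\item For $j<k$, the flags in $F_j$ are not $j$-calm, are at least $\rho_j^{(8)}$ apart, and are at least $1000\rho_j^{(8)}$ from the cores.
\end{itemize}

Finally, we need a condition that makes physical distance and graph distance comparable. On the universal cover, we say that $Q(A,t,b,n)$ holds at a vertex $i$ if:
\begin{itemize}
\item $|x_i-x_j|\le A(d(i,j)+b)$ and $d(i,j)\le A(|x_i-x_j|+b)$ whenever $d(i,j)\le n$;
\item every point within $n/(10A)$ of $x_i$ is within $b$ of some $x_j$ with $d(i,j)\le n$;
\item $\sum_{T\subset B(i,b)}(1+|\nab x|^2)\le tb^2$.
\end{itemize}
For finite $n$ this is a local condition, since a loop is contractible exactly when its edge vectors add up to zero.

Let $O(\theta)$ be either $1$ or $\cos(6\theta-\vartheta)$. Let $Z(h)$ be the periodic grand canonical partition function on $\T$, with $\LL\ge\rho_{K+1}/2$, and with the extra factor $\exp(h\sum_{\rm bonds}O(\theta))$. Bonds are defined with $a=1$.

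\begin{prop}\label{rep}
For $k\le K$ and complex $|h|\le\rho_k^{-2}$, up to a factor that does not depend on $h$,
\be\label{Z}
Z(h)=\sum_{n\ge0}\frac{(-\beta/2)^n}{n!}\sum_{j_1,\dots,j_n\ge k}\int e^{-H_k^h}K_k\prod_{l=1}^nW_{j_l}(z_{2l-1}-z_{2l}).
\ee
The integral is over the $k$-patterns with $2n$ legs and over their placements. The $z_l$ are the positions of the legs, the $W_j$ are periodized, and $K_k$ is a complex measure in the offsets. Everything is holomorphic in $h$, and the following hold.
\begin{enumerate}
\item[(R1)] $H_k^0=H_k$. The function $H_k^h-H_k+h\sum_eO(\arg dx(e))\mathbf1_{|dx(e)|\le1.1}$ is a sum of terms of radius at most $\rho_k$, of total size at most $|h|/\beta$ per vertex.
\item[(R2)] $K_k$ has range $\rho_k$. That is, it is a product over the components of the $\rho_k$-neighborhood of $D_k$, the spots and the legs. Each factor depends only on the decorated component and its edge vectors, and is invariant under rotations when $h=0$.
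\item[(R3)] If there are $p_i$ legs at the vertex $i$, the total variation of $K_k$ is at most
\[
\bar K_k\,\tau_k^{|X|}\prod_iC^{(k+1)p_i}\sqrt{p_i!}.
\]
\item[(R4)] The sum of $K_k$ over marked triangles, flags and spots vanishes unless the condition $Q(C^{k+1},C^{(k+1)^2},\rho_k,\infty)$ holds at every vertex.
\end{enumerate}
\end{prop}

\begin{proof}[Proof for $k=0$]
Expand the Boltzmann factor in powers of $\sum W_j$. The series converges because $V_0$ is superstable and $\sum|W_j|$ is tiny. All later manipulations are done order by order, and by (R4) they involve finitely many complexes.

Triangulate as in Section~\ref{s.stab} and integrate out the attached particles. The law of the random choices factorizes over the components of the neighborhood of the cores, and has density at most $C$ per auxiliary point. A component that occurs in no particle configuration, on any torus, gets weight zero.

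Conversely, suppose that all components of $(G,x)$ do occur and that no triangle outside the cores is strained. Then $x$ has degree one and preserves the orientation of each triangle, so it is a homeomorphism. It is locally Delaunay, hence Delaunay, and $(G,x)$ comes from a configuration.

Now write $\mathbf1_{\text{not strained}}=1-\mathbf1_{\text{strained}}$ on each triangle that is not a core, and mark the triangle when the second term is chosen. Properties (R1), (R2) and (R4) are clear. Property (R3) follows from \eqref{peierls} and $N^pe^{-N^2}\le C^p\sqrt{p!}$.
\end{proof}

The induction step is carried out in Section~\ref{s.step}. The next two subsections assume only that $H_0,\dots,H_k$ have been constructed and satisfy \eqref{soft}.

\subsection{The total weight of the defects}
Write $a=a_k$ and $\En(y)=\sum_T\dist^2(\nab y,a\SO)$. By \eqref{area}, $|G|\ls\LL^2+\En(y)$ for every placement $y$.

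Let $D$ be a set of vertices that contains those of the cores. Let $r(i)-1$ be the largest radius, at most $\LL/100$, of a chart at $i$ that avoids $D$, with $r=1$ on $D$. The function $r$ is $1$-Lipschitz. The \emph{complexity}
\[
m=\sum_ir(i)^{-2}
\]
counts the cells of a Whitney decomposition of the complement of $D$. For instance, two dislocations at distance $r$ have complexity of order $\log r$ and energy of order $\beta\log r$. The next proposition is proved in Appendix~\ref{appA}, and the three lemmas after it in Appendix~\ref{appB}.

\begin{prop}\label{free}
Let $\LL\le2N$. Fix a complex and a homotopy class of placements. Let $y$ be a placement whose edge vectors are the means of the edge vectors under $e^{-H_k}$. Then
\[
\int e^{-H_k}dx\le(\beta\LL|G|)^C\exp\big(-P_k\LL^2-c\beta\En(y)+Cm\log\beta\big).
\]
If $G=\Lambda/\ell\Lambda$ with $\ell=\rho_{k+1}$, and $\LL=a_k\ell$, the integral over the class of $u\mapsto a_ku$ is at least $e^{-P_k\LL^2-C}$. Moreover $|a_k-1|\ls\beta^{-1}\log\beta$, and $\beta|a_k-a_j|^2\ls\tau_j$ for $j<k$.
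\end{prop}

In the three lemmas, $y$ is an arbitrary placement.

\begin{lem}\label{thin}
Suppose that all vertices of $B(i,3n)$ have degree six, with $n\le\LL/100$. Let $\pi:B_{2n}\to G$ be the developing map at $i$. If $\pi$ is not injective on $B_{n/10}$, then the energy $\En$ of $y\circ\pi$ on $B_n$ is at least $cn^2$, and that of $y$ on $B(i,n)$ is at least $cn$.
\end{lem}

\begin{lem}\label{count}
Let $\mathsf c(t)$ be the number of components of the $t$-neighborhood of $D$. Then
\[
m\ls1+\En(y)+|D|+\int_1^{\LL}\mathsf c(t)\,\frac{dt}t .
\]
The number of pairs $(G,D)$ with $m\le t$, each weighted by the inverse of its number of automorphisms, is at most $C^t\LL^5$.
\end{lem}

\begin{lem}\label{ring}
Let $\gamma$ be a $j$-cluster, let $\LL\ge\rho_{j+1}/2$, and let $\Omega$ be the $\rho_j^{(3)}/3$-neighborhood of $\gamma$. Suppose that the energy of $y$ is at most $\rho_j^{1/2}$ on $\Omega$, and at most $\beta^{-3/4}L_j$ on the part of $\Omega$ farther than $\rho_j$ from $\gamma$. Then one of the following holds.
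\begin{enumerate}
\item The restriction of $y$ to $\Omega$ covers some disc of radius $\rho_j$ twice.
\item There is an annulus with the first property of a capsule, on which $y$ has the second property with a constant independent of $C_1$. On at least $cL_j$ of its dyadic shells, $y$ has energy $O(\beta^{-3/4})$.
\end{enumerate}
\end{lem}

\begin{prop}\label{total}
Let $\LL=a_k\rho_{k+1}$. Then
\[
\int e^{\En(y)}e^{-H_k}\bar K_k\le e^{-P_k\LL^2+CL_k},
\]
where the integral is over all $k$-patterns without spots or legs, and $y$ is the mean placement. The patterns with $D_k\ne\emptyset$ contribute at most $\exp(-P_k\LL^2-\beta^{1/7}L_k)$.
\end{prop}

\begin{proof}
Fix the pattern and the homotopy class, and put $\phi=x-y$. Give each core and each marked triangle the price $L_0$. For $j<k$, give each $j$-cluster and each flag of $F_j$ the price $L_j$. Let $\mathsf p$ be the total price.

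\emph{The price bounds the complexity.} Let $\nu_j$ be the largest size of a subset of $D_j$ with mutual distances greater than $\rho_j$. A point of $D_j$ either belongs to a $j$-cluster or has another point of $D_j$ at a distance in $(\rho_j,2\rho_j^{(3)}]$. Hence
\[
2\nu_{j+1}\le\nu_j+\#\{j\text{-clusters}\}+2|F_j| .
\]
Since $1+\ep<2$, it follows that $\sum_{j\le k}L_j\nu_j\ls\mathsf p$. In particular $\mathsf p\ge cL_k$ if $D_k\ne\emptyset$. For $D=D_k$ and $t\ge C\rho_j$ we have $\mathsf c(t)\le\nu_j+\sum_{l\ge j}|F_l|$. So Lemma~\ref{count} gives $m\ls1+\En(y)+\mathsf p$.

\emph{Items paid for by $y$.} These are:
\begin{itemize}
\item the marked triangles with $\dist(\nab y,a\SO)\ge\delta/3$;
\item the flags of $F_j$ whose $10\rho_j^{(8)}$-neighborhood carries energy at least $\rho_j^{1/4}$;
\item the clusters to which case (2) of Lemma~\ref{ring} does not apply.
\end{itemize}
Their total price is $O(\beta^{3/4}\En(y))$. Indeed, the regions in the second hypothesis of Lemma~\ref{ring} are disjoint for all clusters of all levels. The other regions have bounded overlap at each level, and $\sum_jL_j\rho_j^{-1/4}\ls1$. Finally, the integral over $\T$ of the number of preimages under $y$, minus one, is twice the area of the reversed triangles, which is $O(\En(y))$. So $O(\En(y)\rho_j^{-2})$ clusters of level $j$ are in case (1).

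\emph{Items paid for by $\phi$.} If $\bar K_k\ne0$, each remaining item other than a core forces inequalities $\mathsf N(\phi)\ge\theta$, where $\mathsf N$ is a seminorm with $\E\mathsf N(\phi)\le\theta/2$.
\begin{itemize}
\item A marked triangle forces $|\nab\phi|\ge\delta/3$.
\item At a flag, Lemma~\ref{thin} provides the chart, and $y$ is within $\rho_j^{1/4}$ of a similarity on it. So either $\osc\phi\ge\rho_j^{1/2}/2$ on the chart, or $\|\nab\phi\|\ge\rho_j$ on some hexagon of radius $\rho_j$.
\item At a cluster, the annulus of Lemma~\ref{ring} is not a capsule for $x$. If the second property fails, then $\osc\phi$ or $\|\nab\phi\|$ exceeds $R$ on the filled annulus. Otherwise \eqref{shell} fails on $cL_j$ shells of low energy. By rigidity and $\beta R^2|a_k-a_j|^2\ls1$, on each of these
\[
r^{-2}\sum|\phi-\operatorname{mean}\phi|^2\ge C_1L_j/4\beta .
\]
The mean of the left side is $O(L_j/\beta)$, which is small enough when $C_1$ is large.
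\end{itemize}
We take a union bound over the two cases for each cluster. The seminorms of triangles and of shells are bounded by $C\|\nab\phi\|$ on disjoint regions. Each of the others, normalized to be bounded by $\|\nab\phi\|$ on its region, has threshold at least $\rho_j^{1/3}$. We scale it down until its threshold is $L_j\beta^{-1/2}$, which makes overlaps between levels harmless. Now $\sum\mathsf N^2\ls\|\nab\phi\|^2$, and concentration for the function $\sum\theta\,\mathsf N(\phi)$ bounds the probability of all these inequalities by $\exp(-c\beta\sum\theta^2)$. The exponent is at least $c\beta^{1/3}$ times the price of the items concerned.

Combining this with Proposition~\ref{free}, we get
\[
\int e^{-H_k}\bar K_k\,dx\le\exp\big(-P_k\LL^2+CL_k-c\beta\En(y)-\beta^{1/6}\mathsf p\big).
\]
For a given $G$, a homotopy class is determined by two periods, so at most $(\LL+t)^C$ classes have $\En(y)\le t$. Given $(G,D_k)$, the choices of marks and flags, weighted by $e^{-\mathsf p}$, add up to at most $C^{|D_k|}$. We conclude with the count of Lemma~\ref{count} and $m\ls1+\En(y)+\mathsf p$.
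\end{proof}

\subsection{The weight of one cluster}
We transfer this bound from the torus to a hexagon with arbitrary boundary values. The tool is the following variant of an inequality of Cordero-Erausquin and Maurey \cite{cm}. Let $t\in[0,1]^n$ act coordinatewise, and let $f_1,f_2,g_1,g_2\ge0$ be Borel functions on $\mathbb R^n$. If
\[
f_1(x)f_2(x')\le g_1(tx+(1-t)x')\,g_2((1-t)x+tx')\quad\text{for all }x,x',
\]
then
\be\label{four}
\int f_1\int f_2\le\int g_1\int g_2 .
\ee
For $n=1$, parametrize $x$ and $x'$ by the quantiles of $f_1$ and $f_2$. Then use the inequality $(t\dot x+(1-t)\dot x')((1-t)\dot x+t\dot x')\ge\dot x\dot x'$ and Cauchy--Schwarz. The general case follows by integrating one coordinate at a time.

Let $R=\rho_k^{(2)}$ and fix $x$ on $B_R\setminus B_{R/2}$. A \emph{plug} is a filling of the hole by a piece of $k$-pattern, without spots or legs, and by positions, such that the standard annulus is a capsule for a $k$-cluster.

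\begin{lem}\label{plug}
For all boundary values,
\[
\int_{\rm plugs}e^{-H_k}\bar K_k\le e^{-\beta^{1/8}L_k}\int_{\rm flat}e^{-H_k},
\]
where the last integral is over the positions of the vertices of the flat hexagon $B_{R/2}$.
\end{lem}

\begin{proof}
At the cost of a factor $L_k$, fix the shell in \eqref{shell}. Write that condition as $|x-\mathsf g|_r\le\theta$, where $|w|_r^2=r^{-2}\sum|w_u|^2$ and $\theta^2=C_1L_k/\beta$. Let $\mathsf g$ run through a maximal $\theta$-separated set of rigid motions. Let $f_1$ be the integrand for one combinatorial type of plug, restricted to $|x-\mathsf g|_r\le2\theta$. Let $f_2$ be $e^{-H_k(x')}$ on the flat torus of Proposition~\ref{free}, rotated by $\mathsf g$ and restricted to $|x'-\mathsf g|_r\le\theta$. By Markov's inequality, $\int f_2\ge e^{-P_k\LL^2-CL_k}$.

We exchange the interiors of the two systems. Put $w=x-x'$ on the shell, and replace $x$ and $x'$ there by $\frac12(x+x'\pm\mathsf sw)$. The function $\mathsf s$ goes from $-1$ at $\|u\|=5r/4$ to $1$ at $\|u\|=7r/4$. We choose it so that $\omega=1-|\mathsf s|$ vanishes to order $200/\ep$ at both ends and $|\nab\mathsf s|^2\ls\omega/r^2$. We claim that the total energy increases by at most $C\beta|w|_r^2\ls L_k$.

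For a term $U_A$ of $H_k$, let
\[
\Psi(w)=\sum_\pm U_A\big(\tfrac12(x+x'\pm w)\big)-2U_A\big(\tfrac12(x+x')\big).
\]
This is an even function, and the increase is $\Psi(\mathsf sw)-\Psi(w)$. Within distance $r^{1-\ep/20}$ of the ends we have $\omega\ls r^{-10}$, and the increase is negligible. Elsewhere $\omega$ is nearly constant on each term, since all radii are at most $\rho_k\ll r^{1-\ep/20}$. Let $\mathsf s_A$ and $\omega_A$ be the values at the center. For a main term, convexity gives
\[
\Psi(\mathsf sw)\le(1-\omega_A)\Psi(w)+\omega_A\Psi\big((\mathsf s-\mathsf s_A)w/\omega_A\big)\le\Psi(w)-\omega_A\Psi(w)+C\beta r^{-2}\|w\|_A^2 .
\]
For any other term, the increase is at most $C\|D^2U_A\|(\omega_A\|\nab w\|_A^2+Cr^{-2}\|w\|_A^2)$. By the choice of $n_*$ and by \eqref{soft}, the gain from the main terms absorbs the gradient part. This proves the claim.

Now apply \eqref{four}. One of the new systems is the flat hexagon with the given boundary values, and the other is the torus with the plug inserted. Both are within $3\theta$ of $\mathsf g$ on the shell, so summing over $\mathsf g$ counts each flat filling a bounded number of times. Summing over the types of plug counts each pattern on the torus at most $\rho_k^C$ times. Proposition~\ref{total} concludes the proof.
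\end{proof}

\subsection{Proof of Proposition~\ref{rep}: the induction step}\label{s.step}
Write $\rho^{(t)}=\rho_k^{(t)}$, $\tau=\tau_k$ and $\Upsilon=\rho_{k+1}^2$. Then $C\tau\Upsilon\le\rho_k^{-\sigma}$, and $C^{(k+1)^2}$ is smaller than any fixed power of $\rho_k$. Let $|h|\le1/\Upsilon$. By (R1), replacing $H_k^h$ by $H_k$ on a region with $o(\Upsilon)$ vertices changes the integrals below by a factor $1+o(1)$.

A \emph{surgery} of size $R$ replaces some discs of $(G,x)$, much farther than $R$ from one another, by other discs. Each old and each new disc must have a number of vertices comparable to $R^2$, graph diameter $O(R)$, $\|\nab x\|\ls R$ and $\osc x\ls RL_k$. The inverse of a surgery is a surgery.

\begin{lem}\label{Q}
Let $n\ge CA^3b$.
\begin{enumerate}
\item If $Q(A,t,b,n)$ holds everywhere, so does $Q(8A,t,b,\infty)$. One may then increase $b$ at the cost of a factor $A^C$ in $t$.
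\item If $Q(A,t,b,Cn)$ holds within distance $Cn$ of a vertex and $RL_k\le b$, then $Q(CA,A^Ct,Cb,n)$ holds within distance $n$ of that place after a surgery of size $R$.
\end{enumerate}
\end{lem}

\begin{proof}
Call $i$ a lift of $z\in\CC$ if $|x_i-z|\le b$. Two lifts of $z$ are either within $3Ab$ of each other or more than $n$ apart, so the lifts fall into classes. The second condition in $Q$ matches the classes over nearby points bijectively. The classes thus form a covering space of the plane, which is connected because the graph is. So there is one class over each point. Subdividing a segment into steps of length $b$ gives (1), and the last assertion of (1) follows by covering a disc with smaller discs.

A surgery changes graph distances by a bounded factor and an additive $O(R)$, and positions by $O(RL_k)$. It adds to $\sum(1+|\nab x|^2)$ at most a constant times the number of vertices replaced. This gives (2).
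\end{proof}

\emph{Step 1: inserting constraints.} By (R4), we may multiply $K_k$ by any function of $G$, $x$ and the legs that equals $1$ under the condition in (R4). First we insert the condition that all balls of radius $\rho^{(1)}$ have at most $\Upsilon$ vertices. It can fail only near cores, so it is a local factor. Next we insert the indicator $\mathbf 1_Q$ that $Q(A,t,C\rho^{(6)},\rho^{(7)})$ holds at every vertex. Here $A$ and $t$ are the parameters of (R4), enlarged as in Lemma~\ref{Q}. We take them so large that the condition holds at every place that two surgeries of size at most $\rho^{(4)}$ can turn into a $k$-calm vertex.

In Steps 2--4, the factor $\mathbf1_Q$ is carried inside the integrals, always evaluated on the original $(G,x)$, and it affects none of our choices. The bounds in these steps hold with any factor of modulus at most one in its place.

\emph{Step 2: absorbing $W_k$.} By (R4), we may restrict each factor $W_k$ to pairs of legs at distance at most $\rho^{(1)}/10$ in the universal cover. We sum over all these pairs and put a spot at the first leg of each.

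To bound the result, use $(p+q)!\le2^{p+q}p!\,q!$ and $\sqrt{q!}\le C^q\,\E|g|^q$ for a standard Gaussian $g$. Put $\mathsf w=\beta C^{k+1}\rho_k^{-4-9\sigma}$. Let the $g_i$ be independent, and write $j\sim i$ for the allowed pairs. The terms whose first legs occupy a set $Y$ add up to at most
\[
\E\prod_{i\in Y}\Big(e^{\mathsf w|g_i|\sum_{j\sim i}|g_j|}-1\Big)\le(4\mathsf w\Upsilon)^{|Y|}\,\E\exp\Big(\frac1{4\Upsilon}\sum_{i\in Y}\sum_{j\sim i}|g_i||g_j|\Big)\le(C\mathsf w\Upsilon)^{|Y|}\le\tau^{|Y|}.
\]
So (R3) persists, with $C\tau$ per spot and one more constant factor per leg. The range is now $O(\rho^{(1)})$.

\emph{Step 3: removing clusters.} For each $k$-cluster that has a capsule, choose one uniformly. Integrate out everything inside its hexagon $B_{R/2}$, where $R=\rho^{(2)}$, and put in a flat hexagon with a spot at its center. The new positions are distributed according to $e^{-H_k^h}$, restricted to $\|\nab x\|^2\le C_2R^2$ and normalized. Move the legs from the old vertices to the new ones by a uniformly chosen map that is at most $C$-to-one, and change their offsets so that their positions stay fixed. This leaves \eqref{Z} unchanged.

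The boundary values have an extension with $\|\nab x\|\ls R$. By convexity and concentration, the restriction therefore has probability at least $\frac12$ if $C_2$ is large. The majorant $\bar K_k$ factorizes over the plugs and the rest. The spots inside a plug add up to at most $(1+C\tau)^{CR^2}\le2$. By Lemma~\ref{plug}, each new spot has weight at most $\tau$.

Distances up to $\rho^{(3)}$ between the remaining points of $D_k$ are unchanged, and so are their possible capsules. Hence no remaining $k$-cluster has a capsule. The range is now $O(\rho^{(3)})$.

\emph{Step 4: smoothing.} Let $R'=\rho^{(4)}$. Consider a spot $i$ that has a chart of radius $100R'$ and is farther than $\rho^{(5)}$ from $D_k$, from the legs and from the other spots. Its factor $\kappa_i(x)=O(\tau)$ depends only on $B(i,R'/4)$. Let $\chi'$ and $\chi$ be smooth, compactly supported cutoff functions of $\|\nab x\|^2_{B(i,R')}/R'^2$. We take $\chi'=1$ when $i$ is $k$-calm, and $\chi=1$ on a much larger interval. Let $\E_i$ be the average over the positions in $B(i,R'/2)$ with weight $e^{-H_k^h}$. Without changing \eqref{Z}, we replace $\kappa_i$ by
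\[
(1-\chi')\kappa_i+z_i,\qquad z_i=\chi\,\frac{\E_i[\chi'\kappa_i]}{\E_i[\chi]} .
\]
As in Step 3, the denominator has modulus at least $\frac12$ on the support of the numerator. So $|z_i|\ls\tau$. The same formula defines $z_i$ at every vertex with a core-free chart of radius $100R'$, and we put $z_i=0$ elsewhere.

For $h=0$, the function $z_i$ satisfies the bounds \eqref{soft}. To differentiate $\E_i$ in a direction $w$, subtract the mean of $w$ and cut it off to a field $\tilde w$ that vanishes on $B(i,R'/4)$. Then $\|\nab\tilde w\|\ls\|\nab w\|$. Shift the integration variables along $\tilde w$. No derivative falls on $\kappa_i$, and both $\operatorname{Var}DH_k[\tilde w]$ and $D^2H_k[\tilde w,\tilde w]$ are $O(\beta\|\nab w\|^2)$.

\emph{Step 5: expanding the constraints.} Steps 3 and 4 are surgeries. Because of $\mathbf1_Q$ and Lemma~\ref{Q}, the weight is now supported on pairs $(G,x)$ that satisfy $Q(CA,A^Ct,C\rho^{(6)},\infty)$. This gives (R4) at level $k+1$. It also lets us insert the local condition that balls of radius $3\rho^{(9)}$ have at most $\Upsilon$ vertices. The remaining operations are identities at fixed $G$, $x$ and legs, so they preserve (R4).

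Assign each condition in $\mathbf1_Q$ to its vertex, or to the center of the capsule if that vertex was removed. Keep as they are the conditions assigned within distance $1000\rho^{(8)}$ of a core. Give the other vertices independent uniform labels. Select such a vertex if one of its conditions fails and it has the smallest label among the failing ones within distance $\rho^{(8)}$. Some vertex is selected exactly when one of these conditions fails. So their product equals $\prod_i(1-\mathbf1_{i\text{ selected}})$.

Expand this product, average over the labels, and put the vertices of each term into $F_k$. They are $\rho^{(8)}$ apart, and by Step 1 they are not $k$-calm. We obtain a weight $K'$ of range $O(\rho^{(8)})$.

\emph{Step 6: exponentiating.} Put $H_{k+1}^h=H_k^h-\sum_i\log(1+z_i)$. Then \eqref{soft} holds, and (R1) follows from the Schwarz lemma. View $K'$ as a function of the set of spots, and define
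\[
K''(X)=\prod_{i\in X}(1+z_i)^{-1}\sum_{Y\subset X}K'(Y)\prod_{i\in X\setminus Y}(-z_i).
\]
Then $e^{-H_k^h}\sum_XK'(X)=e^{-H_{k+1}^h}\sum_XK''(X)$, and $K''$ still has weight $O(\tau)$ per spot.

Call the legs and the points of $D_k\cup F_k$ \emph{anchors}. Suppose that $i\in X$ is farther than $\rho^{(9)}$ from the anchors and from the other spots. If $i$ is $k$-calm, then $K'(Y\cup\{i\})=z_iK'(Y)$ for all $Y\subset X\setminus\{i\}$, and so $K''(X)=0$. If it is not, we turn it into a flag of $F_k$. Every remaining spot is within $\rho^{(9)}$ of an anchor or of another spot.

\emph{Step 7: merging spots.} Among the spots farther than $\rho^{(9)}$ from the anchors, choose uniformly a maximal $3\rho^{(9)}$-separated subset $Y$. Take $Y$ as the new set of spots, and sum over the old set $X$. Each point of $Y$ has a partner of its own in $X$. So the sum over $X$ is at most
\[
(C\tau^2\Upsilon)^{|Y|}(1+C\tau)^{\Upsilon(|Y|+\#\mathrm{anchors})}\le\tau_{k+1}^{|Y|}\exp(\rho_k^{-\sigma}\,\#\mathrm{anchors}).
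\]
This defines $K_{k+1}$ and proves (R3). All choices were local and equivariant, and the range and the offsets are less than $\rho_{k+1}$. This gives (R2). \qed

\subsection{Proof of Theorem~\ref{main} and Corollary~\ref{lj}}
Take $\ell=\rho_{K+1}$, $\LL=a_K\ell$ and $h=t/\ell^2$, with $t$ real and fixed. We use \eqref{Z} at level $K$ and let $K\to\infty$.

By (R4) we may assume $|G|\le\rho_K^{2+3\ep}$. By (R3), the terms with spots or legs then add up to $o(1)\bar K_K$. By (R1), $|H_K^h-H_K|\ls|t|(1+\En(y)/\ell^2)$. We compare Proposition~\ref{total} with the lower bound in Proposition~\ref{free}. This shows that, up to a relative error $o(1)$, only the patterns with $D_K=\emptyset$ and $\En(y)\le\ell$ contribute, and they have weight $K_K=1$.

Such a complex is a quotient of $\Lambda$, so $y$ is affine by symmetry. Thus $\nab y=a_Ke^{i\theta_0}+o(1)$ for some angle $\theta_0$, and $|G|=\ell^2(1+o(1))$. On each triangle, $\E|\nab x-\nab y|^2\ls1/\beta$. By (R1), turning on $h$ multiplies the contribution of this complex by $e^{3tO(\theta_0)}$, up to an error that vanishes when $K\to\infty$ and then $\beta\to\infty$.

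Let $\mathsf B$ be the number of bonds on $\T$, and let $\Psi=\sum_{\rm bonds}e^{6i\theta}$. Take $O=1$, and then average over $\vartheta$ in $O=\cos(6\theta-\vartheta)$. In the same double limit we get, for every $t$,
\[
\E\,e^{t\mathsf B/\ell^2}\to e^{3t},\qquad\E\,I_0(t|\Psi|/\ell^2)\to I_0(3t),
\]
where $I_0$ is the modified Bessel function. The variables $\mathsf B/\ell^2$ and $|\Psi|/\ell^2$ are bounded, so both tend to $3$ in mean. All of this is uniform in $V$.

The potential $V$ is superstable and has an integrable tail. So a subsequence of the periodic Gibbs measures converges locally to a translation-invariant Gibbs state \cite{ruelle,georgii}. By the triangle inequality and translation invariance on $\T$, the mean modulus per unit area of the sum of $e^{6i\theta}$ over any fixed box is at least $\E|\Psi|/|\T|$. This passes to the limit. The ergodic components of the limit are Gibbs states. By the ergodic theorem, the average of $|\psi_1|$ over these components is at least $3\varrho-o(1)$ as $\beta\to\infty$, while the average of $\mathsf n_1$ is at most $3\varrho+o(1)$. For large $\beta$, some component is therefore $\iota$-ordered. This proves Theorem~\ref{main}.

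For the Lennard-Jones gas, measure lengths in units of a small number $a$. The potential becomes $V_a=r^{-12}-a^6r^{-6}$, the inverse temperature becomes $\beta'=4\beta a^{-12}$, and the activity becomes $a^2\mathsf z$. For small $a$, Theorem~\ref{main} applies with $v=r^{-12}$ and $\mathsf z=a^{-2}e^{\beta'\mu(V_a)}$. This activity is continuous in $a$ and tends to infinity as $a\to0$, since $\mu(v)>0$. So it takes all large values. The Riesz case is the same, without the perturbation. \qed

\appendix
\section{Proof of Proposition~\ref{free}}\label{appA}
Write $H=H_k$, $a=a_k$ and $\En=\En(y)$. A \emph{net} is a maximal set of vertices with $d(p,p')\ge\min(r(p),r(p'))/100$ for $p\ne p'$. It has $O(m)$ points and contains $D$, and every vertex $i$ is within $r(i)/100$ of it.

Call a centered random field \emph{thermal} if $\beta\E|\nab\zeta|^2\ls1$ on each triangle. Put $\omega_n=n^{-2-\sigma}$. Let $U_A$ be a main, tail or soft term of radius $n$. Let $x$ and $f$ be deterministic fields, $\zeta$ a thermal field, and $w$ any random field. With norms dual to $\|\nab\cdot\|$,
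\be\label{terms}
\begin{gathered}
\|D^2U_A\|\ls\beta\omega_n,\qquad|\E U_A(x+\zeta)-U_A(x)|\ls\omega_n,\\
\E\|DU_A(x+\zeta)-DU_A(x)\|^2\ls\beta\omega_n^2,\\
\E\big|(D^2U_A(x+\zeta)-D^2U_A(x))[f,w]\big|\ls\beta^{1/2}\omega_n\|\nab f\|(\E\|\nab w\|^2)^{1/2}.
\end{gathered}
\ee
For soft terms this follows from \eqref{soft}. The other terms are sums of functions of difference quotients with bounded second and third derivatives, and their Hessian is $O(\beta n^{-s})$.

\emph{Step 1: frames.} On the ball $B(p,r(p)/10)$ around each net point, rigidity gives a rotation. Add to $D$ the vertices with $r\le1000$ and the balls on which the average of $\dist^2(\nab y,a\SO)$ exceeds a small constant. This increases $m$ by $O(m+\En)$.

Elsewhere, neighboring rotations are close. We glue them with a partition of unity and normalize. This gives a field $R_i$ of unit complex numbers, defined in charts, and numbers $\mathsf e_i$ with $\sum\mathsf e_i^2\ls\En$, such that
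\[
|\nab y-aR_i|\ls\mathsf e_i\ \text{ at }i,\qquad r|\nab R|+r^2|\nab^2R|\ls\min(\mathsf e_i,1)\ \text{ on }B(i,r(i)/10).
\]
From now on $r$ and $m$ refer to the enlarged set $D$. We call an error \emph{admissible} if it is $O(\beta^{1/2}\En+m\log\beta)$. An example is $\log\beta\sum\mathsf e_i/r(i)$.

\emph{Step 2: removing the long waves.} Fix a vertex $o$. Up to $O(\log\beta\LL)$, the free energy $\mathsf F=-\log\int e^{-H}$ equals $\Gamma(H(y+\cdot)+\beta|\phi_o|^2)$, because this Gibbs measure is centered.

Let $\phi_p$ be the average of $\phi$ over $B(p,r(p)/400)$, and switch on $\beta\sum_p|\phi_p|^2$ gradually. By the variance inequality, $\Gamma$ increases by at most $\log\det(I+\Sigma)$. Here $\Sigma$ is the covariance of the $\phi_p$ under the Gaussian measure with energy $c\|\nab\phi\|^2+|\phi_o|^2$. Differences between neighboring net points have bounded variance under this measure. Taking differences along a spanning tree and using Hadamard's inequality, we get $\det(I+\Sigma)\le C^m|G|$. Hence
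\be\label{A1}
\mathsf F\ge\E H(y+\phi)-\Ent\phi-Cm-C\log(\beta\LL|G|),
\ee
where $\phi$ is the new minimizer. It is thermal, and $\beta\E|\phi_i|^2\ls r(i)^2$ by the Poincar\'e inequality. Put $\tilde\phi_i=\bar R_i\phi_i$ off $D$, and $\tilde\phi_i=\phi_i$ on $D$. Off $D$, this is a tangent vector field on $G$. It satisfies the same bounds and has the same entropy.

\emph{Step 3: the unstrained model.} Let $r_0=10^4n_1$. Put $\ell_i=1$ if $r(i)<r_0$. Otherwise let $\ell_i$ be the largest power of two below $r(i)/1000$. We \emph{keep} the main term at $i$ if $r(i)\ge r_0/2$, and any other term at $i$ if its radius is at most $\ell_i$. For a kept term and a tangent field $\zeta$, read in a chart, put
\[
K_A(\zeta)=U_A(au+\zeta)-U_A(au)-DU_A(au)[\zeta].
\]
Define
\[
\HH=\sum_{A\text{ kept}}K_A+\beta\sum_i\ell_i^{-2}|\mathsf A_{\ell_i}\zeta(i)|^2 .
\]
We call the summands of the last sum regulators. Let $\HH_\ell$ be the same Hamiltonian with $\ell_i$ replaced by $\min(\ell_i,\ell)$. Let $\HH_\ell^{\rm flat}$ be its analogue on $\Lambda/N\Lambda$, with $\ell_i=\ell$ everywhere.

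By the Poincar\'e inequality, the Hessians of these Hamiltonians control $\beta(|\nab w|^2+\ell^{-2}|w|^2)$, where $\ell$ is the local scale. So their centered minimizers are thermal, and $\beta\E|\sum f_i\zeta_i|^2\ls\ell^2\sum|f_i|^2$.

\begin{lem}\label{local}
Consider two such Hamiltonians, or convex combinations of Hamiltonians of consecutive scales. Suppose that both have local scale comparable to $\ell$ on a common chart $B_r$, with $r\ge100\ell$. Their centered minimizers can be coupled so that their difference $w$ satisfies
\[
J(B):=\beta\,\E\sum_B\big(|\nab w|^2+\ell^{-2}|w|^2\big)\ls1
\]
for every hexagon $B\subset B_{r/2}$ of radius $\ell$. If the Hamiltonians agree on $B_r$, then $J(B_{r/4})\ls(\ell/r)^6$. For $\ell=1$, this remains true if the $K_A$ are multiplied by a common factor in $[0,1]$.
\end{lem}

\begin{proof}
Run the two Langevin dynamics with the same noise on $B_r$, and take a jointly stationary law. For a cutoff $\eta$, stationarity of $\E\|\eta w\|^2$ gives
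\[
\E\big(D\HH(\zeta)-D\HH'(\zeta')\big)[\eta^2w]=0 .
\]
The linear tilts drop out because $\E w=0$. A common term contributes $\mathsf q(w,\eta^2w)$, where $\mathsf q$ is an averaged Hessian. If $\tilde\eta$ is $\eta$ minus its value at the center of the term, then
\be\label{ims}
\mathsf q(w,\eta^2w)=\mathsf q(\eta w,\eta w)+\mathsf q(w,\tilde\eta^2w)-\mathsf q(\tilde\eta w,\tilde\eta w).
\ee

For the first claim, let $I(\rho)=\beta\E\|\nab w\|^2$ on the hexagon of radius $\rho\le4\ell$ concentric with $B$. Let $\eta$ drop from $1$ to $0$ between the radii $\rho$ and $\rho+b/2$, and let $\vartheta$ be a small constant. We use \eqref{ims} for the terms of radius at most $\vartheta b$, and the bound on $DU_A$ in \eqref{terms} for the longer ones. The regulators contribute $O(1)$, by the variance bound. The Poincar\'e inequality at scale $\vartheta b$ and the variance bound give
\[
\beta b^{-2}\E\|w\|^2\ls\vartheta^2I(\rho+b)+C_\vartheta(\ell/b)^4 .
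\]
Altogether, $I(\rho)\le2^{-6}I(\rho+b)+C(\ell/b)^4$. Iterate this with $b=2^{-j}\ell$ until $b$ is of order one, and finish with $I\ls\ell^2$. This gives $I(2\ell)\ls1$, and hence $J(B)\ls1$.

If the Hamiltonians agree, we use \eqref{ims} for all terms and regulators. This gives $J(B_\rho)\ls(\ell/r)^2J(B_{\rho+r/16})$. Apply it four times, starting from $J(B_{r/2})\ls(r/\ell)^2$. When $\ell=1$ the regulators alone control the gradient, which proves the last assertion.
\end{proof}

\emph{Step 4: the free energy of the unstrained model.} We claim that
\be\label{A2}
\big|\Gamma(\HH)-|G|\,N^{-2}\Gamma(\HH^{\rm flat}_{\ell_*})\big|\ls m .
\ee
Interpolate linearly from $\HH_{2\ell}$ to $\HH_\ell$ for each dyadic $\ell$, and finally switch off the $K_A$ in $\HH_1$. Do the same in the flat model. At the end both models are products of identical Gaussians.

At scale $\ell$, the derivative of $\Gamma$ is a sum over the vertices of expectations of size $O(\ell^{-2})$. If $\ell\le\ell_i/8$, Lemma~\ref{local} and \eqref{terms} show that the expectation at $i$ differs from its flat value by $O(\ell^{-2}(\ell/r(i))^3)$. Summing over $\ell$ gives $O(r(i)^{-2})$ for each vertex, which is \eqref{A2}.

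\emph{Step 5: expansion in the strain.} For a kept term $A$ of radius $n$ centered at $i$, put $f=\bar R_iy-au$ and $\varpi_u=\bar R_iR_u-1$. Let $\mathsf e_A^2=\|\nab f\|^2+n^2\mathsf e_i^2$, so that $\sum_A\omega_n\mathsf e_A^2\ls\En$. By invariance under rotations,
\[
U_A(y+\phi)=U_A(au+\tilde\phi+f+\varpi\tilde\phi).
\]
Expand this around $au+\tilde\phi$, and expand $U_A(y)$ around $au$. We have $\beta\E\|\nab(\varpi\tilde\phi)\|^2\ls\mathsf e_A^2$. By \eqref{terms}, the two Taylor remainders differ in mean by $O(\beta^{1/2}\omega_n\mathsf e_A^2)$. Up to an admissible total error, therefore,
\[
\E U_A(y+\phi)=U_A(y)+\E K_A(\tilde\phi)+\Phi_A(\tilde\phi),\qquad\Phi_A(\zeta)=\E\,DK_A(\zeta)[f+\varpi\zeta].
\]

Let $\zeta$ and $\zeta'$ be coupled fields that satisfy the bounds of Step 2, and let $w=\zeta-\zeta'$. Since $\E w=0$, we may subtract $D^2U_A(au)[w,f]$ before using \eqref{terms}. This gives
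\be\label{lip}
|\Phi_A(\zeta)-\Phi_A(\zeta')|\ls\omega_n\mathsf e_A\Big(\beta\,\E\sum_A\big(|\nab w|^2+r^{-2}|w|^2\big)\Big)^{1/2}.
\ee

We apply \eqref{lip} first to $\tilde\phi$ and the minimizer $\zeta$ of $\HH$. The regulators have expectation $O(m)$ at $\tilde\phi$. So Talagrand's inequality gives, for some coupling,
\[
\sum\E K_A(\tilde\phi)-\Ent\tilde\phi\ge\Gamma(\HH)-Cm+c\beta\,\E\sum\big(|\nab w|^2+r^{-2}|w|^2\big).
\]
The last term lets us replace $\Phi_A(\tilde\phi)$ by $\Phi_A(\zeta)$, at a total cost $O(\En)$. Next, around each net point, the first part of Lemma~\ref{local} lets us replace $\zeta$ by the minimizer $\zeta^\ell$ of $\HH_\ell^{\rm flat}$, with $\ell=\ell_i$. The total cost is $O(\En+m)$.

The law of $\zeta^\ell$ is invariant under $\zeta_u\mapsto-\zeta_{-u}$, so only the even part of $\varpi$ contributes to $\Phi_A(\zeta^\ell)$. This part is controlled by $\nab^2R$, and it contributes $O(n^{-\sigma}\mathsf e_i/r(i))$.

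In the remaining part $\E\,DK_A(\zeta^\ell)[f]$, we double $\ell$ repeatedly until it reaches $\ell_*$. We use Lemma~\ref{local} and average \eqref{lip} over the translates of $A$ in a hexagon of radius $\ell$. Each doubling then costs $O(\omega_n\mathsf e_An/\ell)$. All these errors are admissible.

For the weak terms, and the main terms that were not kept, we use Jensen's inequality. For the other terms that were not kept we use \eqref{terms}. This costs $O(m)$, because their radius is at least $cr(i)$.

\emph{Step 6: the linear terms.} Let $\hat U_A$ be $U_A$ with $\beta\lambda\langle\det\rangle$ removed if $A$ is a main term. We remove the determinant from the weak terms as well. By \eqref{area}, what is removed adds up to $2\beta\lambda\LL^2$. Put $\kappa=P_k-2\beta\lambda$ and
\[
\mathsf T_A=D\hat U_A(au)+\E\,DK_A(\zeta^{\ell_*}).
\]
By the interpolation of Step 4, $N^{-2}\Gamma(\HH_{\ell_*}^{\rm flat})=O(\log\beta)$ for every spacing in $[0.9,1.1]$. With \eqref{U}, this shows that $\kappa=O(\log\beta)$ and that $a$ is close to $1$.

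The function $f_k(\alpha)-P_k|\alpha|^2$ depends only on $|\alpha|$ and has a local minimum at $a$. Using $\zeta^{\ell_*}$ as a trial field, we find a smooth upper bound for it that touches it at $a$. The derivative of this bound must vanish, which means that
\be\label{tune}
\sum_{A\text{ centered at }0}\mathsf T_A[\alpha u]=2\kappa a\Re\alpha\qquad(\alpha\in\CC).
\ee
In particular $\beta|a-1|\ls\log\beta$, and therefore $\|\mathsf T_A\|\ls\omega_n\log\beta$.

Write $\mathsf T_A[w]=\Re\sum_et_e\bar b_e\,dw(e)$, where $b_e$ is the lattice vector of the edge $e$. By averaging, we may take $t$ invariant under the six rotations, with $\sum|t_e|\ls n\omega_n\log\beta$. Then
\[
\mathsf T_A[f]=\Re\sum_et_{e-i}\big(\bar R_i\bar b_e\,dy(e)-a\big).
\]
Fix an edge $e$ with $r\ge Cn$, and sum over $i$. The weights $t_{e-i}$ are symmetric about the midpoint of $e$. So we may replace $R_i$ by the mean $R_e$ of its values at the two ends of $e$, with an error $O(n^{-\sigma}\mathsf e\log\beta/r)$ in the coefficient of $dy(e)$. For an edge with $r\le Cn$, the whole sum is of this size. By \eqref{tune}, up to admissible errors,
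\[
\sum_A\mathsf T_A[f]=\frac{2\kappa a}3\sum_e\big(\Re\bar R_e\bar b_e\,dy(e)-a\big)=\frac\kappa2\sum_T(\det\nab y-a^2)=\kappa\LL^2-\kappa a^2|G| .
\]
The second equality is the linearization of the determinant on each triangle. By \eqref{A2}, the constants $\hat U_A(au)$, the constant per vertex in $H$, and $\Gamma(\HH)$ add up to $\kappa a^2|G|+O(m\log\beta)$. The number of vertices thus cancels.

It remains to bound $\hat U_A(y)-\hat U_A(au)-D\hat U_A(au)[f]$ from below. For a main term, it is at least
\[
c\lambda\beta\langle\dist^2(\nab y,a\SO)\rangle-C\log\beta\,\|\nab f\|^2 .
\]
Near rigid motions, this follows from Taylor's formula in the best-fitting frame, since $D\hat U_A(au)$ annihilates infinitesimal rotations. Away from them it follows from \eqref{U}. Together with the weak terms and the main terms that were not kept, this gives $c\lambda\beta\En$. By the choice of $n_*$ and by rigidity, the tail terms take away at most half of this. The soft terms give admissible errors. Returning to \eqref{A1}, we obtain the upper bound of the proposition.

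\emph{Step 7: the other assertions.} On $\Lambda/\ell\Lambda$ all terms are kept and $m\ls1$. Integrating first over translations shows that $\int e^{-H}$ is at least the integral with the regulators added. That integral is at least $e^{-H(au)-\Gamma(\HH)}$, so \eqref{A2} gives the lower bound.

The same comparison on $\Lambda/N\Lambda$, together with the upper bound for $\LL=a'N$, gives
\[
f_k(a')\ge P_ka'^2+c\beta(a'-a_k)^2-\tau_K .
\]
Take $a'=a_j$ and use $|f_k-f_j|\ls\tau_j$. \qed

\section{Geometry of complexes}\label{appB}

\begin{proof}[Proof of Lemma~\ref{thin}]
Two points of $B_{n/10}$ with the same image give an automorphism $g\ne\mathrm{id}$ of $\Lambda$ with $\pi\circ g=\pi$ on $B_{n/2}$. If $g$ were a rotation, its center would lie in $B_{n/2}$, which contradicts local injectivity. So $g$ is a translation by some $b$ with $\|b\|\le n/5$.

For a lift $\tilde y$ of $y\circ\pi$ to $\CC$, the difference $\tilde y(u+b)-\tilde y(u)$ is a constant element of $\LL\Lambda$. If the average energy on $B_n$ were small, rigidity would put this constant within $|b|/2$ of $aRb$ for some rotation $R$. That is impossible, which proves the first claim.

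If $G$ has diameter less than $n$, some loop of length at most $2n$ has a nonzero period, and the energy is at least $c\LL^2/n\ge cn$. Otherwise, a simple path of length $n/2$ starts at every vertex. Its lifts to $B_{2n}$ are disjoint, so every vertex has $O(n)$ preimages in $B_n$. The second claim follows.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{count}]
Give $G$ the flat metric made of unit equilateral triangles. Its cone points lie in $D$. For all but finitely many $t$, the boundary of the $t$-neighborhood $D^t$ consists of circular arcs of radius $t$. Let $l(t)$ be their total length, and let $\vartheta_j$ be the turning angles at the reentrant corners where they meet. The total curvature of $D^t$ is zero, so the Gauss--Bonnet formula gives $l/t-\sum\vartheta_j=2\pi\chi(D^t)$. As in \cite{hartman}, it follows that
\[
l'=l/t-\sum2\tan(\vartheta_j/2)\le2\pi\chi(D^t)\le2\pi\mathsf c(t).
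\]
The function $l$ has no upward jumps. Hence
\[
\sum_i\big(1+\min(d(i,D),\LL)\big)^{-2}\ls|D|+\int_1^\LL\mathsf c(t)\frac{dt}t+\frac{|G|}{\LL^2}.
\]
This accounts for all vertices except those with $r(i)<10^{-4}\min(d(i,D),\LL)$. At such a vertex, Lemma~\ref{thin} applies with $n=\min(d(i,D),\LL)/100$. Sum its first conclusion over these vertices, with weights $n^{-2}$. Reversing segments shows that each triangle is counted with bounded total weight. So there are $O(\En(y))$ such vertices. This proves the bound on $m$.

For the count, take a net as in Appendix~\ref{appA}, and move each of its points $p$ by at most $r(p)/1000$. This produces at least $\prod cr(p)^2$ distinct sets $P\supset D$, each with $|P|\ls m$. The flat surface has a Delaunay triangulation with vertex set $P$ \cite{bs}, and its edges at $p$ have length $O(r(p))$.

The triangulated surface and the set $P$ are determined by three pieces of data: the combinatorial Delaunay triangulation, the relative rotations of lattice frames on adjacent faces, and the lattice vectors of the edges. There are $C^{|P|}$ choices for the first two \cite{bc}, and $C^{|P|}\log\LL$ choices for the dyadic sizes of the $r(p)$. Since every face closes up, all edge vectors are determined by those of a spanning tree and of two more edges. This leaves at most $C\LL^4\prod Cr(p)^2$ choices. There are $C^{|P|}$ choices for $D$ and the cores. Dividing by the number of sets $P$ gives the result.
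\end{proof}

\begin{proof}[Proof of Lemma~\ref{ring}]
Write $\rho=\rho_j$, $r_1=\rho_j^{(1)}$ and $R=\rho_j^{(2)}$. Fix $o\in\gamma$, and let $\hat d$ be the distance to $o$ in the flat metric. Along a simple path of length $n$ in $\Omega$, the map $y$ varies by $O(n+n^{1/2}\rho^{1/4})$. So all loops in $\Omega$ have period zero and are contractible. In particular $\Omega\ne G$, and $y$ lifts to a map $\Omega\to\CC$ with $y(o)=0$.

Consider a point with $10\rho\le\hat d\le10R$. By Lemma~\ref{thin}, it has a chart of radius $\hat d/1000$. By rigidity, $y$ is within $o(\hat d)$ of a map $\mathsf g(au)$ on this chart. The rotations of overlapping charts differ by $O(\rho^{1/4}/\hat d)$, which is summable over dyadic scales. Gluing the maps $\mathsf g(au)$ gives a smooth map $\bar y$ with $|\bar y-y|=o(\hat d)$ and $\dist(\nab\bar y,a\SO)=o(1)$.

A shortest path from $o$ is straight once it has left $\gamma$. Following it gives $|\bar y|=(a+o(1))\hat d+O(\rho)$. So $\bar y$ is a proper local diffeomorphism from a nonempty region $\mathcal A$ onto the annulus $\{ar_1/2<|z|<2aR\}$, that is, a covering. If it has at least two sheets, then $y$ covers a common disc of radius $\rho$ from two disjoint charts, by Brouwer's theorem. This is case (1).

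Otherwise $\mathcal A$ is an annulus. On most of its $cL_j$ dyadic scales, the energy is $O(\beta^{-3/4})$. Go once around $\mathcal A$ at such a scale, through a bounded number of charts. By rigidity and the Poincar\'e inequality, the maps $\mathsf g(au)$ of consecutive charts differ by $O(\beta^{-3/8})$ in quadratic mean. So the holonomy of $\mathcal A$, which is an automorphism of $\Lambda$, moves a chart by $o(1)$ on average. It is therefore trivial.

The developing map $\mathcal A\to\CC$ is thus well defined. After a lattice translation, its composition with $\bar y^{-1}$ is $C^1$-close to a linear similarity. So it is injective, and its image contains $\{r_1\le\|u\|\le R\}$. This gives the embedded annulus.

The side of its inner boundary that contains $\gamma$ lies in $\{\hat d\le2r_1\}$. All loops there are contractible, so this side is a disc. Its signed area under $y$ is $O(r_1^2)$, so it has $O(r_1^2+\rho^{1/2})$ triangles. The bounds on $\nab y$ and $\osc y$ follow, and we are in case (2).
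\end{proof}

\end{document}
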